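\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Symplectic resolutions in dimension four]{Planes, roots and symplectic resolutions\\ in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andreatta and Wi\'sniewski described the symplectic resolutions of $\C^4/(\Z_{n+1}\wr\Z_2)$ by means of a root system. We treat an arbitrary four-dimensional singularity which has a projective symplectic resolution. Its symplectic resolutions, projective or not, correspond to the self-dual upper sets of a finite poset of planes, and any two are connected by Mukai flops. The covering relations of this poset are given by simple roots. The class group of the singularity has rank at most one. If the rank is one, the poset consists of the weights of a minuscule representation, from a short list, and their negatives. If the rank is zero, it is a union of such weight posets.
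\end{abstract}

\maketitle

\section{Introduction}

A four-dimensional \emph{local symplectic contraction} is a morphism $X\to Y$ such that
\begin{itemize}
\item $X$ is a smooth complex fourfold carrying a symplectic form,
\item $Y$ is normal and affine,
\item the morphism is projective and birational.
\end{itemize}
By a \emph{resolution} of $Y$ we mean any smooth variety with a proper birational crepant morphism to $Y$. Such a variety is symplectic, but it need not be projective over $Y$.

Andreatta and Wi\'sniewski \cite{AW} showed that the movable cone of $X$ is dual to the cone spanned by the essential curves $e_1,\dots,e_r$, which behave like simple roots. They also showed that hyperplanes cut it into the nef cones of the projective resolutions. Their main theorem, \cite[Thm.~1.1]{AW}, identifies these hyperplanes for $\C^4/(\Z_{n+1}\wr\Z_2)$: they are $(e_0-\alpha)^\perp$, where $\alpha$ runs through the positive roots of $A_n$. They proposed this as a model for all four-dimensional contractions.

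Later work went to higher dimensions. Namikawa \cite{Na} proved that the chambers of any conical symplectic singularity come from a hyperplane arrangement. The arrangement was determined for wreath products by Bellamy and Craw \cite{BC}, and for quiver varieties by Bellamy, Craw and Schedler \cite{BCS}. Lewis and Shlykov \cite{LS} classified the quiver varieties of dimension four. Non-projective resolutions, which exist already in dimension four, were constructed by Arbo and Proudfoot \cite{AP} and by Kaplan and Schedler \cite{KS}, and Hubbard \cite{Hu} classified them for hyperpolygon spaces. All these explicit results start from a presentation of $Y$ as a quotient. Here we return to the general four-dimensional case, and we assume neither a presentation nor a $\C^*$-action.

In Section \ref{s:all} we consider the finite set $\Lambda$ of planes which are flopped between projective resolutions. It has an involution $\lambda\mapsto-\lambda$, which takes a plane to its flop. It also has a partial order, generated by setting $\lambda<\mu$ when the planes $-\lambda$ and $\mu$ meet. We recover all the resolutions from this poset, and we show that its covering relations are given by simple roots.

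In Section \ref{s:roots} we compute $\Lambda$ when $Y$ is not $\Q$-factorial. A sequence of flops then sweeps through the whole central fibre and cuts it into cells. The result is new even for projective resolutions. It extends the theorem of Wierzba and Wi\'sniewski \cite{WW} that a small contraction has a single plane. Section \ref{s:examples} contains examples and says what remains open.

The following theorem collects the results. In it $Y$ is a sufficiently small \'etale neighbourhood of a point, or a cone (see \ref{ss:contr}). We write $[\lambda]$ for the class of a line in the plane $\lambda$, and $W$ for the Weyl group.

\begin{theorem}\label{main}
Let $X\to Y$ be a four-dimensional local symplectic contraction.
\begin{enumerate}
\item The resolutions of $Y$ are in bijection with the upper sets $I\subset\Lambda$ which contain exactly one element of each pair $\pm\lambda$. The resolution $X_I$ is projective if and only if some movable class is positive on $I$. The resolutions $X_I$ and $X_{I'}$ are connected by $|I\setminus I'|$ Mukai flops. If $\mu$ covers $\lambda$, then $[\mu]-[\lambda]$ is a simple root.
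\item The local class group of $Y$ has rank at most one. Suppose that the rank is one. Then the root system is simply laced, and $\Lambda=W\lambda\sqcup-W\lambda$, where $W\lambda$ is the weight poset of a minuscule representation $V$. The projective resolutions correspond to the chambers cut out of the movable cone by the hyperplanes $(w\lambda)^\perp$, $w\in W$. All the resolutions correspond to the upper sets of $W\lambda$.
\item Up to diagram automorphisms, $V$ is one of the following, where $\C^a$, $a\ge1$, is the standard representation of $A_{a-1}$:
\begin{itemize}
\item $\C^a\otimes\C^b\otimes\C^c$;
\item $\C^a\otimes V'$, where $V'$ is $\bigwedge^2\C^n$, the vector representation of $D_n$, a half-spin representation of $D_5$, or the $27$-dimensional representation of $E_6$;
\item $\bigwedge^3\C^n$, a half-spin representation of $D_6$ or $D_7$, or the $56$-dimensional representation of $E_7$.
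\end{itemize}
\item If the rank is zero, then $\Lambda$ is a union of weight posets from this list.
\end{enumerate}
\end{theorem}

\section{Notation and preliminaries}

\subsection{Symplectic contractions}\label{ss:contr}
Varieties are separated integral schemes of finite type over $\C$. Let $X\to Y$ be as above and let $0\in Y$. All fibres have dimension at most $2$. Outside a finite set, $Y$ is locally the product of a smooth surface and a Du Val singularity. The same holds for every partial contraction of $X$; see \cite{Wi,Ka}. We shrink $Y$ so that this finite set is contained in $\{0\}$ and every component of the singular locus contains $0$. The fibre of a resolution over $0$ is denoted by $F$.

Let $N^1$ and $N_1$ be the real vector spaces of divisors and of curves on $X$, modulo numerical equivalence over $Y$. All resolutions are isomorphic in codimension one, so they share these spaces. We assume that
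\begin{equation}\label{local}
H_2(F,\R)\longrightarrow N_1\quad\text{is an isomorphism.}
\end{equation}
This holds if $Y$ is a cone with vertex $0$. In general it holds on a small \'etale neighbourhood of $0$, by Artin approximation and the rationality of the singularities of $Y$. It will be used only in Section \ref{s:roots}.

Let $E_1,\dots,E_r$ be the exceptional prime divisors. Let $e_i\in N_1$ be the class of a component of a general fibre of $E_i$ over its image. We call the $e_i$ the \emph{simple roots}. Every irreducible complete curve outside $F$ has one of these classes. The local class group of $Y$ has rank $\dim N^1-r$.

\subsection{Chambers and flops}
We use the following results from \cite[Thms.~3.2, 3.3, 3.5, 4.1]{AW}, \cite{Wi} and \cite[Thm.~1.1]{WW}.

\begin{theorem}\label{known}
\begin{enumerate}
\item The simple roots are linearly independent, and the movable cone is $\Mov=\{\theta\in N^1:\theta\cdot e_i\ge0\text{ for all }i\}$.
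\item The small $\Q$-factorial modifications of $X$ which are projective over $Y$ are smooth and finite in number. Their nef cones are spanned by finitely many semiample classes, and they subdivide $\Mov$.
\item Every non-trivial fibre of a small symplectic contraction of a fourfold is a plane $\bP^2$, and it can be flopped by a Mukai flop.
\end{enumerate}
\end{theorem}

We call the ample cones \emph{chambers}, and we write $X_C$ for the resolution with ample cone $C$. A class $\theta\in\overline C$ defines a contraction $X_C\to Y_\theta$, whose target does not depend on $C$. If $\theta$ lies in the interior $\Mov^\circ$, this contraction is small. The other resolutions whose nef cones contain $\theta$ then arise by flopping some of its fibres.

Consider a Mukai flop of a plane whose lines have class $\ell$. Let $G$ be the exceptional divisor of the blow-up of this plane. If $L$ is a divisor and $L'$ is its transform, then on the blow-up
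\begin{equation}\label{flop}
L'=L+(L\cdot\ell)\,G .
\end{equation}
So the flop adds $k\ell$ to the class of a curve whose strict transform has degree $k$ on $G$.

\subsection{Rational curves}
On a symplectic fourfold $X$, every component of $\Hom(\bP^1,X)$ which consists of non-constant maps has dimension at least $5$. This is due to Ran \cite{Ran}; see also \cite[Thm.~1.1]{Wi}. Projectivity is not needed. Indeed, the symplectic form gives a surjection $H^1(\bP^1,f^*T_X)\to H^1(\bP^1,\Omega_{\bP^1})$, and the obstruction cone lies in its kernel \cite[\S4]{KL}. The next lemma is an argument of the kind used in \cite{WW}.

\begin{lemma}\label{ruling}
Let $X$ be a resolution of $Y$ obtained from a projective one by Mukai flops. Let $S\subset F$ be an irreducible surface and let $\widetilde S$ be its minimal desingularization. If $f$ is a general fibre of a $\bP^1$-fibration of $\widetilde S$, then the class of $f$ in $N_1$ is a simple root.
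\end{lemma}

\begin{proof}
Let $H$ be a component of $\Hom(\bP^1,X)$ through $f$. Suppose that its members stay in $F$. Then they stay in $S$, and a general one lifts to a free curve $C\subset\widetilde S$. This curve degenerates to the sum of $f$ and of curves contracted in $S$. The canonical class of $\widetilde S$ is non-negative on the latter. Hence $\dim H\le -K_{\widetilde S}\cdot C+2\le4$, which is impossible. So a general member of $H$ maps birationally onto a curve outside $F$.
\end{proof}

\section{All resolutions in dimension $4$}\label{s:all}

\subsection{Flopping planes}
Glue the varieties $X_C$ along the largest open sets on which they are isomorphic over $Y$. The result is a smooth non-separated scheme $\cM$. Its points, closed or not, are determined by their local rings in $\C(Y)$. Resolutions of quiver varieties are assembled from such open sets in \cite{Hu,KS}.

\begin{lemma}\label{open}
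Every resolution $X$ of $Y$ is an open subscheme of $\cM$.
\end{lemma}

\begin{proof}
Let $U\subset X$ be an affine open set. Embed it as an open set in a smooth variety $X'$ which is projective over $Y$. The discrepancy divisor of $X'\to Y$ is effective and disjoint from $U$. Run the minimal model program of $X'$ over $Y$ \cite{BCHM}. Every contracted curve lies in the transform of that divisor, so $U$ is never modified. The output is a small $\Q$-factorial modification of the projective resolutions, so it is one of the $X_C$. Thus $X\to\cM$ is a local isomorphism. It is injective because $X$ is separated.
\end{proof}

\begin{definition}
A \emph{flopping plane} is a subset of $\cM$ which is a non-trivial fibre of $X_C\to Y_\theta$ for some $C$ and some $\theta\in\Mov^\circ\cap\overline C$. We index these planes as $P_\lambda$, $\lambda\in\Lambda$. The flop of $P_\lambda$ is $P_{-\lambda}$. The class of a line in $P_\lambda$ is $[\lambda]$, and we write $\theta\cdot\lambda$ for $\theta\cdot[\lambda]$.
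\end{definition}

We have $[-\lambda]=-[\lambda]\ne0$. Let $H_\lambda=[\lambda]^\perp\cap\Mov^\circ$. If $\theta'$ is close to $\theta\in\Mov^\circ$, then $Y_{\theta'}\to Y_\theta$ resolves exactly those singular points whose lines are not orthogonal to $\theta'$. Hence the set of $\theta\in H_\lambda$ for which $P_{\pm\lambda}$ are the two planes over a singular point of $Y_\theta$ is open and closed. It is therefore all of $H_\lambda$. This is the argument of \cite[Thm.~3.3]{AW}. We also note that
\begin{equation}\label{side}
\text{if $X_C$ meets $P_\lambda$ in $\cM$, then $C$ is positive on $\lambda$.}
\end{equation}
Indeed, a sufficiently divisible class in $C$ has a section which does not vanish at the common point.

By a \emph{valuation} we mean a valuation of $\C(Y)$ with a centre on $Y$. It has one centre on each resolution, and possibly several on $\cM$. If it has a centre on $P_\lambda$, it has one on $P_{-\lambda}$.

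\begin{lemma}\label{tree}
The centres of a valuation $v$ on $\cM$ are the vertices of a tree $T_v$. There is one edge for each pair $\pm\lambda$ such that $v$ has a centre on $P_\lambda$, and this edge joins the centres on $P_\lambda$ and on $P_{-\lambda}$. If a vertex lies in $X_C$, then it is on the same side of this edge as the centre on $P_\lambda$ if and only if $C$ is positive on $\lambda$.
\end{lemma}

\begin{proof}
The sets $H_\lambda$ for different such pairs are disjoint, since $v$ has only one centre on each $Y_\theta$. So they cut the convex set $\Mov^\circ$ into regions whose adjacency graph is a tree. The centre of $v$ on $X_C$ depends only on the region containing $C$. The two regions adjacent to $H_\lambda$ give the centres on $P_{\pm\lambda}$. Distinct regions give distinct centres: apply \eqref{side} to the first edge of the path between them.
\end{proof}

Write $\lambda\to\mu$ if $P_{-\lambda}$ and $P_\mu$ are distinct and meet in $\cM$. Apply Lemma \ref{tree} to a valuation centred at a common point. It shows that the half of $\Mov^\circ$ on which $\lambda$ is positive is strictly contained in the half on which $\mu$ is positive. Hence $\to$ generates a partial order $<$ on $\Lambda$. The involution reverses this order, and $\lambda$ is never comparable with $-\lambda$. If $\pm\lambda$ and $\pm\mu$ are edges of one tree $T_v$, then the path between them shows that $\lambda$ is comparable with $\mu$ or with $-\mu$.

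\subsection{Orientations}
The following notion is borrowed from Sageev's construction of cube complexes \cite{Sa}.

\begin{definition}
An \emph{orientation} is an upper set $I\subset\Lambda$ with $\Lambda=I\sqcup-I$. We put
\[X_I=\cM\setminus\bigcup_{\lambda\notin I}P_\lambda .\]
\end{definition}

Any $I$ with $\Lambda=I\sqcup-I$ directs the edges of each tree $T_v$: the edge $\pm\lambda$ points towards $P_\lambda$ if $\lambda\in I$. The set $I$ is an orientation exactly when no vertex of any $T_v$ has two outgoing edges. In that case each $T_v$ has a unique sink, and all its edges point towards that sink.

\begin{theorem}\label{bijection}
The map $I\mapsto X_I$ is a bijection from the orientations to the resolutions of $Y$. The resolution $X_C$ corresponds to the set of $\lambda$ on which $C$ is positive.
\end{theorem}

\begin{proof}
Let $I$ be an orientation. The centres of $v$ in $X_I$ are the sinks of $T_v$, so there is exactly one.

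We claim that $X_I$ is open. It is constructible, so it is enough to show that it contains every generization $y$ of a point $x\in X_I$. Suppose that $y\in P_\lambda$. Choose a valuation $v$ centred at $x$ which is composite with a valuation centred at $y$. As $P_\lambda$ is complete, $v$ has a centre on $P_\lambda$. Any $X_C$ containing $x$ contains $y$, so $C$ is positive on $\lambda$ by \eqref{side}. Thus the sink $x$ lies on the side of $P_\lambda$, and $\lambda\in I$. This proves the claim. By the valuative criterion $X_I$ is separated and proper over $Y$, so it is a resolution.

Conversely, let $X\subset\cM$ be a resolution. For $\lambda\in\Lambda$, let $Z\subset X$ be the total transform of $P_\lambda$. It consists of the centres on $X$ of the valuations which have a centre on $P_\lambda$, so it is the same for $-\lambda$. It is connected, by Zariski's connectedness theorem. By Lemma \ref{tree}, for each $x\in Z$ the chambers $C$ with $x\in X_C$ all have the same sign on $\lambda$. This sign is locally constant on $Z$, hence constant. Let $I$ be the set of $\lambda$ for which it is positive. Then $I$ directs every tree $T_v$ towards the centre of $v$ on $X$. So $I$ is an orientation and $X=X_I$.

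The two constructions are inverse to each other, and the second one gives the stated orientation for $X_C$.
\end{proof}

\begin{corollary}\label{flops}
The plane $P_\lambda$ is contained in $X_I$ if and only if $\lambda$ is a minimal element of $I$. Its Mukai flop then replaces $\lambda$ by $-\lambda$ in $I$. Any two resolutions $X_I$ and $X_{I'}$ are connected by $|I\setminus I'|$ Mukai flops.
\end{corollary}

\begin{proof}
We have $P_\lambda\subset X_I$ exactly when $\lambda\in I$ and $\mu\notin I$ for all $\mu\to\lambda$. This means that $\lambda$ is minimal in $I$. Exchanging $\lambda$ for $-\lambda$ then gives an orientation, whose resolution is $(X_I\setminus P_\lambda)\cup P_{-\lambda}$. Finally, a minimal element of $I\setminus I'$ is minimal in $I$, because $I'$ is an upper set.
\end{proof}

\subsection{Planes and essential curves}

\begin{theorem}\label{covers}
If $\mu$ covers $\lambda$, then $[\mu]-[\lambda]$ is a simple root.
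\end{theorem}

\begin{proof}
We first put $P=P_{-\lambda}$ and $P'=P_\mu$ into one resolution. Consider the upper set
\[\{\nu:\ \nu\ge-\lambda,\ \text{ or }\ \nu>\lambda,\ \text{ or }\ \nu\ge\mu,\ \text{ or }\ \nu>-\mu\}.\]
It contains no pair $\pm\nu$, because nothing lies strictly between $\lambda$ and $\mu$ and no element is comparable with its negative. If an upper set without such a pair misses both of $\pm\nu$, we may add all elements $\ge\nu$ without creating a pair. So our set extends to an orientation $I$. Both $-\lambda$ and $\mu$ are minimal in $I$, so $P,P'\subset X_I$.

The two planes meet, since $\lambda\to\mu$. They share no curve, since the contraction of $P$ would then contract $P'$. Let $U$ be a small neighbourhood of $F$. The intersection form on $H_4(U,\Q)=H_4(F,\Q)$ is positive definite for a projective resolution \cite{dCM}. A Mukai flop preserves this property: the flopped plane has square $3$, and its orthogonal complement is the image of the homology of the common open set. Hence $(P-P')^2>0$ on $X_I$, that is, $P\cdot P'\le2$. In particular the tangent planes of $P$ and $P'$ at a common point $p$ are different.

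Now flop $P$. The transform of $P'$ is a finite birational image of the blow-up of $P'$ along $P\cap P'$. So its minimal desingularization dominates the blow-up of $P'$ at $p$, and it is ruled by the lines through $p$. A general such line is not tangent to $P$. By \eqref{flop} its transform has class $[\mu]-[\lambda]$, and Lemma \ref{ruling} applies.
\end{proof}

If $[\mu]-[\lambda]=e_i$, we say that the cover has \emph{colour} $i$. Part (1) of Theorem \ref{main} is now proved.

\section{Root systems and the structure of $\Lambda$}\label{s:roots}

\subsection{The central fibre}\label{ss:cells}
In this subsection we assume that $\dim N^1>r$. Fix a non-zero rational class $D$ orthogonal to all the simple roots, and let
\[\Lambda^+=\{\lambda\in\Lambda:D\cdot\lambda>0\}.\]
By Theorem \ref{covers}, comparable elements have the same degree on $D$. In particular, two distinct planes from $\Lambda^+$ never meet.

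For general $A\in\Mov^\circ$, the line $A+tD$ lies in $\Mov^\circ$. For $t\gg0$ it gives a projective resolution $X_+$ on which $D$ is nef. For $t\ll0$ it gives a resolution $X_-$ on which $-D$ is nef. List the elements $\lambda_1,\dots,\lambda_N$ of $\Lambda^+$ in any order which extends $<$. By Corollary \ref{flops}, flopping their planes $P_1,\dots,P_N$ in turn gives
\[X_+=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_N=X_- .\]

The sets $U_k=P_k\cap X_+$ are disjoint, and $U_1\cup\dots\cup U_k=X_+\setminus X_k$ is closed. Their union is the whole central fibre $F$ of $X_+$. To see this, note that the central fibre of $Y_D\to Y$ is connected and of positive dimension, and that $D$ is ample on it. So all sections of positive multiples of $-D$ vanish on $F$. These sections have no common zero on $X_-$, hence $F\cap X_-=\emptyset$.

\begin{lemma}\label{cells}
If $U_k$ is not empty, one of the following holds.
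\begin{enumerate}
\item[(a)] $U_k=P_k$.
\item[(b)] $U_k$ is the complement of a point $p$ in $P_k$. The map $X_+\to Y_D$ sends it onto a curve and contracts the lines through $p$.
\item[(c)] $U_k$ is the complement of a line in $P_k$. The map $X_+\to Y_D$ sends it to a point.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $D$ so that $D\cdot\lambda_k=1$. Let $T\to P_k$ be a sequence of blow-ups which maps to the graphs of the first $k-1$ flops. Let $G_j$, $j<k$, be the pull-back to $T$ of the exceptional divisor of the $j$-th flop. The divisor $G=\sum G_j$ is effective and integral, and its image in $P_k$ is $P_k\setminus U_k$.

If $G_j\ne0$, then some valuation has centres on both $P_j$ and $P_k$. So $\lambda_j$ is comparable with $\pm\lambda_k$, and $D\cdot\lambda_j=1$. Let $h$ be the pull-back of a line. By \eqref{flop}, the pull-back of $D$ from $X_+$ to $T$ is $h-G$. This class is nef, so $G\cdot h\le1$.

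If $G\cdot h=1$, then $h-G\equiv0$ by the Hodge index theorem. Then $G$ is the pull-back of a line, which is case (c). If $G\cdot h=0$, then $G$ is exceptional and $G^2\ge-1$. So either $G=0$, which is case (a), or $G^2=-1$. In the latter case the nefness of $h-G$ forces $G$ to be the total transform of a single point of $P_k$, which is case (b).
\end{proof}

\begin{proposition}\label{least}
Suppose that $\dim N^1>r$.
\begin{enumerate}
\item We have $\dim N^1=r+1$ and $\Lambda=\Lambda^+\sqcup-\Lambda^+$. The poset $\Lambda^+$ has a least element $\lambda$, and its classes span $N_1$.
\item Distinct curves in a fibre over $Y\setminus\{0\}$ have distinct classes. Thus $(-E_i\cdot e_j)$ is a simply laced Cartan matrix.
\item The elements covering $\lambda$ have their colours in distinct components of the Dynkin diagram. Each of their planes meets $P_{-\lambda}$ transversally in one point.
\end{enumerate}
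\end{proposition}

\begin{proof}
(1) The sets $U_k$ have no odd Borel--Moore homology. So the homology of $F$ is the sum of their Borel--Moore homologies. As $F$ is connected, there is exactly one set of type (a). These sets are the planes of the minimal elements of $\Lambda^+$. Hence $\Lambda^+$ has a least element $\lambda$, and we may rescale $D$ to have degree $1$ on all of $\Lambda^+$.

By \eqref{local}, a basis of $N_1$ consists of $[\lambda]$ and one class $f_k$ for each set of type (b). Here $f_k$ is the closure in $X_+$ of a general line through $p$. It is a component of the fibre $\Phi$ of $X_+\to Y_D$ over a general point of a curve $B$, the image of $U_k$. At this point $Y_D$ has a transversal Du Val singularity. So $\Phi$ deforms to a general fibre over a component of the singular locus of $Y$, and $f_k$ is a simple root. The simple roots are independent and orthogonal to $D$. It follows that $\dim N_1=r+1$ and that each simple root is $f_k$ for exactly one $k$.

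In case (b) only one $G_j$ meets a general line through $p$, so $f_k=[\lambda_k]-[\lambda_j]$. Thus the classes of $\Lambda^+$ span $N_1$. Finally, suppose that some element of $\Lambda$ has degree $0$ on $D$. Then some minimal element $\mu$ of the orientation of $X_+$ has degree $0$. Its plane lies in $F$, so it meets some $P_k$. This gives $-\mu<\lambda_k$, which is impossible.

(2) Let $\Phi$ and $B$ be as above. The curve $\Phi$ is the union of the finite set $\Phi\cap P_\lambda$ and of affine lines lying in sets of type (b). Since $\Phi$ is connected, the same homology count shows that $\Phi\cap P_\lambda$ is a single point. So exactly one curve of $P_\lambda$ maps onto $B$, and it does so birationally. In particular $D\cdot B$ is a positive integer.

A general line in a set $U_k$ over $B$ has degree $1$ on $D$, so it maps birationally onto $B$ as well. Hence $U_k$ contributes only one component to $\Phi$. The components of $\Phi$ therefore have distinct classes. Every component of the singular locus of $Y$ arises in this way, because every simple root is some $f_k$.

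(3) Let $\mu$ cover $\lambda$, and choose the order so that $\mu=\lambda_2$. The set $P_\mu\cap P_{-\lambda}$ is finite and non-empty, so $U_2$ is of type (b), with $f_2=[\mu]-[\lambda]$. The equality $G^2=-1$ says that the intersection is transversal. The closure of $U_2$ in $X_+$ contains the line of $P_\lambda$ dual to the intersection point, and this line maps onto $B$.

Two different covers have disjoint planes, so they give different lines in $P_\lambda$. By the proof of (2) they give different curves $B$. The sets of type (b) over one curve $B$ account for all the simple roots of one component of the Dynkin diagram. So the two colours lie in different components.
\end{proof}

\subsection{Localization}
Here $Y$ is arbitrary again. Let $J\subset\{1,\dots,r\}$. The \emph{$J$-component} of $\mu\in\Lambda$ is its connected component in the graph formed by the covers with colours in $J$. Let $\Mov_J$ be the face of $\Mov$ orthogonal to the $e_j$, $j\in J$.

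\begin{lemma}\label{localize}
Suppose that $[\mu]$ takes both signs on $\Mov_J$. Then the $J$-component of $\mu$, with its covers, is the poset $\Lambda^+$ of a contraction $X'\to Y'$ with class group of rank one. Here $Y'$ is an \'etale neighbourhood of a point of a partial resolution of $Y$. The simple roots of $Y'$ map to roots $e_j$ with $j\in J$. For $j\in J$, the divisor $E_j$ pulls back to the sum of the exceptional divisors of $X'$ whose roots map to $e_j$.
\end{lemma}

\begin{proof}
Choose $\theta$ in the relative interior of $\Mov_J$ with $\theta\cdot\mu=0$. Choose a rational class $D$ orthogonal to the $e_j$, $j\in J$, with $D\cdot\mu>0$. Take $A\in\Mov^\circ$ general, $t_0$ large, and then $\epsilon>0$ small. The resolutions along the segment $\theta+\epsilon(A+tD)$, $t_0\ge t\ge-t_0$, all map to $Y_\theta$. The divisors contracted by these maps are the $E_j$ with $j\in J$. The planes flopped along the segment are the $P_\nu$ with $\theta\cdot\nu=0<D\cdot\nu$, and each of them maps to a point of $Y_\theta$.

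Let $y$ be the image of $P_\mu$, and let $Y'$ be a neighbourhood of $y$ as in \ref{ss:contr}. Over $Y'$ the class $D$ is non-zero and orthogonal to all simple roots. So Proposition \ref{least} applies to $Y'$. Our sequence of flops begins with $D$ nef over $Y'$ and ends with $-D$ nef over $Y'$. Hence the planes over $y$ in this sequence are exactly the elements of $\Lambda^+$ for $Y'$.

The relation $\nu\to\nu'$ means that some point of $P_{-\nu}$ is untouched by the flops until $P_{\nu'}$ is flopped, and that it lies on $P_{\nu'}$. So this relation is the same for $Y$ and for $Y'$. A cover for $Y'$ changes the class by one simple root, so it is a cover for $Y$, with colour in $J$. Conversely, suppose that a cover with colour in $J$ has one end over $y$. Then its other end also belongs to our sequence, and it lies over $y$ because the planes meet. Since $\Lambda^+$ is connected, the lemma follows.
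\end{proof}

If $Y$ is not $\Q$-factorial, the hypothesis of the lemma always holds, since $\Mov_J$ then contains the line $\R D$ of \ref{ss:cells}.

\subsection{Minuscule weights}
Assume again that $\dim N^1=r+1$. The Weyl group $W$ acts on $N_1$ by $s_i\beta=\beta+(E_i\cdot\beta)e_i$. Choose a $W$-invariant scalar product with $(e_i,\beta)=-E_i\cdot\beta$. A class $\beta$ is \emph{minuscule} if $E_i\cdot w\beta\in\{0,\pm1\}$ for all $i$ and $w$. Its \emph{weight poset} is $W\beta$, with the covers $\gamma<\gamma+e_i$ for $E_i\cdot\gamma=1$; see \cite{Pr}. This poset has the \emph{diamond property}: if $\gamma+e_i$ and $\gamma+e_j$ are distinct covers of $\gamma$, then $e_i$ and $e_j$ are orthogonal and $\gamma+e_i+e_j$ covers both. The same holds downwards.

\begin{theorem}\label{minuscule}
The class $[\lambda]$ of the least element is minuscule, and $\mu\mapsto[\mu]$ is an isomorphism of $\Lambda^+$ onto its weight poset.
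\end{theorem}

\begin{proof}
If $r=0$ there are no covers, so $\Lambda^+=\{\lambda\}$.

Let $r=1$. By Proposition \ref{least}, $\lambda$ has exactly one cover $\mu$. After flopping $\lambda$ and $\mu$, the set $X_2\setminus X_+$ is the union of $P_{-\mu}$ and the blow-up of $P_{-\lambda}$ at a point. On both surfaces $-D$ is nef, so this set contains no line of a third plane $P_3$. Then $U_3$ would be of type (a) or (b), and there is only one set of each type. So $\Lambda^+=\{\lambda,\mu\}$. On $X_+$ the divisor $E_1$ contains $U_2$, so it meets $P_\lambda$. It does not contain $P_\lambda$, since it is covered by curves of degree $0$ on $D$. Hence $E_1\cdot\lambda>0$. Replacing $D$ by $-D$ gives $E_1\cdot\mu<0$. As $E_1\cdot e_1=-2$, we get $E_1\cdot\lambda=1$.

For $r\ge2$ we use induction on $|\Lambda^+|$. If $J\ne\{1,\dots,r\}$, then every $J$-component is smaller than $\Lambda^+$, because $\Lambda^+$ spans $N_1$. By Lemma \ref{localize} it is a minuscule weight poset. For $J=\{i\}$ the root system of $Y'$ is a sum of copies of $A_1$, by Proposition \ref{least}(2). So the $\{i\}$-components are Boolean lattices. This has two consequences.
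\begin{enumerate}
\item[(i)] The number $E_i\cdot\nu$ is the number of upper covers of $\nu$ of colour $i$ minus the number of its lower covers of colour $i$.
\item[(ii)] The multiset of classes of $\Lambda^+$ is invariant under each $s_i$, hence under $W$.
\end{enumerate}

By (i) and Proposition \ref{least}(3), the class $-[\lambda]$ restricts to a fundamental weight, or to zero, on each component of the Dynkin diagram. Only $\lambda$ has class $[\lambda]$. So by (ii) each class in $W[\lambda]$ occurs exactly once. Every class which occurs is conjugate to an antidominant class $\beta\in[\lambda]+\sum\Z_{\ge0}e_i$, and
\[\|[\lambda]\|^2-\|\beta\|^2=([\lambda]-\beta,\,[\lambda]+\beta)\ge0 .\]
Thus no class is longer than $[\lambda]$.

Suppose that $[\lambda]$ is minuscule. Then $[\lambda]$ is the only such $\beta$, so $\Lambda^+$ maps bijectively onto $W[\lambda]$. By (i) the covers are those of the weight poset, and we are done.

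Suppose that $[\lambda]$ is not minuscule. Then $-[\lambda]$ restricts to a non-minuscule fundamental weight on a component of type $D$ or $E$. There is a connected subdiagram $K$, containing the branch node and its neighbours, on which this weight restricts to the highest root. If the node of the weight is not an end node, take $K$ of type $D$, with that node next to the end of its tail. If it is an end node, take the subdiagram $E_6$, $E_7$ or $E_8$ whose adjoint node it is. So there is a class $z$, orthogonal to the roots of $K$, such that $z+\alpha\in W[\lambda]$ for every root $\alpha$ of $K$. In particular $\|[\lambda]\|^2=\|z\|^2+2$.

Let $o$ be the branch node and let $a,b,c$ be its neighbours. For $k\in\{o,a,b,c\}$, let $Z_k$ be the set of upper covers of colour $k$ of the element of class $z-e_k$. This element has no lower cover of colour $k$, since $z-2e_k$ is too long. So $|Z_k|=2$ by (i).

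By (i) again, the element of class $z-e_o-e_a$ is covered by those of classes $z-e_o$ and $z-e_a$. The diamond property in its $\{o,a\}$-component shows that $Z_o$ meets $Z_a$. In the same way $Z_o$ meets $Z_b$ and $Z_c$. Since $|Z_o|=2$, two of these three sets meet, say $Z_a$ and $Z_b$. The diamond property in an $\{a,b\}$-component now gives an element of class $z-e_a-e_b$. This class has square $\|z\|^2+4$, so it is too long. This is a contradiction.
\end{proof}

\begin{proposition}\label{width}
No element of $\Lambda^+$ has four upper covers.
\end{proposition}

\begin{proof}
Otherwise Lemma \ref{localize} gives a contraction whose root system is $A_1^4$. Let $\mu_1,\dots,\mu_4$ be the covers of its least element $\lambda$. They give all the sets of type (b). Their planes meet $P_{-\lambda}$ transversally in distinct points $p_1,\dots,p_4$.

We claim that no three of these points are collinear. Flop $\lambda$, $\mu_1$ and $\mu_2$. The set $X_3\setminus X_+$ is the union of $P_{-\mu_1}$, $P_{-\mu_2}$ and the blow-up $S$ of $P_{-\lambda}$ at $p_1$ and $p_2$. Let $m\subset S$ be the transform of the line $p_1p_2$. By \eqref{flop} we have $D|_S\equiv-m$. So $m$ is the only curve in $X_3\setminus X_+$ on which $D$ is positive. Take for $\lambda_4$ the common cover of $\mu_1$ and $\mu_2$. The set $U_4$ is non-empty and is not of type (a) or (b). So $P_4$ has a line in $X_3\setminus X_+$, and this line is $m$. Since $P_4$ does not meet $P_{\mu_3}$, the point $p_3$ is not on $m$. This proves the claim.

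Now flop $\lambda,\mu_1,\dots,\mu_4$. The transform of $P_{-\lambda}$ is its blow-up at four points in general position, and it is ruled by the conics through them. Their class is $-2[\lambda]+\sum[\mu_i]$, which has degree $2$ on $D$. This contradicts Lemma \ref{ruling}.
\end{proof}

\begin{corollary}\label{pieces}
Let $Y$ be $\Q$-factorial, let $\mu\in\Lambda$, and write $[\mu]=\sum m_ie_i$. If the coefficients $m_i$ with $i\notin J$ take both signs, then the $J$-component of $\mu$ is a minuscule weight poset in which no element has four upper covers. For every $\mu$ there is such a set $J$ with $r-2$ elements.
\end{corollary}

\begin{proof}
Apply Lemma \ref{localize}, Theorem \ref{minuscule} and Proposition \ref{width}. The coefficients of $[\mu]$ take both signs because $[\mu]^\perp$ meets $\Mov^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) was proved in Section \ref{s:all}. Part (2) follows from Proposition \ref{least} and Theorem \ref{minuscule}. Indeed, no element of $\Lambda^+$ is comparable with an element of $-\Lambda^+$, so an orientation is the same as an upper set of $\Lambda^+$.

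For (3), note that $V$ is non-trivial on every simple factor, since its weights span $N_1$. The largest number of upper covers of a weight is additive in tensor products over the simple factors. For the simply laced minuscule representations it is as follows.
\[
\begin{array}{c|c|c|c|c}
\bigwedge^k\C^n & D_n\text{ vector} & D_n\text{ half-spin} & E_6 & E_7\\ \hline
\min(k,n-k) & 2 & \lfloor n/2\rfloor & 2 & 3
\end{array}
\]
By Proposition \ref{width} the sum is at most $3$, which gives the list. Part (4) is Corollary \ref{pieces}.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Resolutions of $\C^4/(\Z_{n+1}\wr\Z_2)$}
This singularity is $\Q$-factorial, with simple roots $e_0$ and $e_1,\dots,e_n$. By \cite[\S\S6.6--6.7]{AW} it has one flopping plane in each class $\pm(e_0-\alpha)$, where $\alpha$ is a positive root of $A_n$.

Omit $0$ and $k$ from $J$. The pieces given by Corollary \ref{pieces} are then the rectangles $\{e_0-(e_i+\dots+e_j):i\le k\le j\}$ and their negatives. They are weight posets of $\C^k\otimes\C^{n+1-k}$. These rectangles fit together to form the root poset of $A_n$. So the orientations are the order ideals of the root poset. By a theorem of Shi \cite{Sh}, these ideals correspond to the chambers of \cite[Thm.~1.1]{AW}. Thus Theorem \ref{bijection} specializes to the bijection of Andreatta and Wi\'sniewski.

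\subsection{Quiver varieties and plane partitions}
Let $V$ be in the list of Theorem \ref{main}(3). Let $\omega$ and $\omega^*$ be the highest weights of $V$ and of its dual, and let $c\le3$ be the largest number of upper covers of a weight. Add two vertices to the Dynkin diagram. Join the first to the nodes of $\omega$ and the second to the nodes of $\omega^*$, and join the two to each other by $3-c$ edges. Give the new vertices dimension $1$, and give the diagram the dimension vector $\omega+\omega^*$, written in simple roots. This defines a four-dimensional quiver variety. The description of its chambers in \cite{BCS} shows that it realizes $V$; compare the classification in \cite{LS}. So no entry can be removed from the list.

For $V=\C^a\otimes\C^b\otimes\C^c$ the upper sets are the plane partitions in an $a\times b\times c$ box. They correspond to the lozenge tilings of a hexagon, in agreement with the construction of \cite{AP}. For $V=\bigwedge^3\C^{n+2}$ they are the totally symmetric plane partitions in a cube of side $n$. By Stembridge's formula \cite{St}, any singularity of this type has exactly
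\[\prod_{1\le i\le j\le k\le n}\frac{i+j+k-1}{i+j+k-2}\]
resolutions. This number grows exponentially in $n^2$. The number of chambers is only $e^{O(n\log n)}$, so for large $n$ almost all the resolutions are non-projective.

\subsection{What remains open}
In the $\Q$-factorial case our description of $\Lambda$ is less complete than in the other case. We have not proved that distinct flopping planes have distinct classes, nor that their classes lie in one orbit of $\pm W$. Proposition \ref{least}(2) confirms \cite[Conj.~4.2]{AW} only for singularities which are not $\Q$-factorial. We do not claim that $V$ determines $Y$, and we have not considered resolutions by algebraic spaces which are not schemes.

\begin{thebibliography}{BCHM}

\bibitem[AW]{AW} M.~Andreatta, J.~A.~Wi\'sniewski, \emph{4-dimensional symplectic contractions}, Geom. Dedicata 168 (2014); arXiv:1101.4884.

\bibitem[AP]{AP} M.~Arbo, N.~Proudfoot, \emph{Hypertoric varieties and zonotopal tilings}, Int. Math. Res. Not. (2016).

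\bibitem[BC]{BC} G.~Bellamy, A.~Craw, \emph{Birational geometry of symplectic quotient singularities}, Invent. Math. 222 (2020).

\bibitem[BCS]{BCS} G.~Bellamy, A.~Craw, T.~Schedler, \emph{Birational geometry of quiver varieties and other GIT quotients}, arXiv:2212.09623.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[dCM]{dCM} M.~A.~de Cataldo, L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[Hu]{Hu} A.~Hubbard, \emph{All crepant resolutions of hyperpolygon spaces via their Cox rings}, arXiv:2406.04117.

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KS]{KS} D.~Kaplan, T.~Schedler, \emph{Nonprojective crepant resolutions of quiver varieties}, arXiv:2505.08624.

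\bibitem[KL]{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[LS]{LS} S.~Lewis, P.~Shlykov, \emph{Nakajima quiver varieties in dimension four}, arXiv:2510.15160.

\bibitem[Na]{Na} Y.~Namikawa, \emph{Poisson deformations and birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[Pr]{Pr} R.~Proctor, \emph{Bruhat lattices, plane partition generating functions, and minuscule representations}, European J. Combin. 5 (1984).

\bibitem[Ran]{Ran} Z.~Ran, \emph{Hodge theory and deformations of maps}, Compositio Math. 97 (1995).

\bibitem[Sa]{Sa} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem[Sh]{Sh} J.-Y.~Shi, \emph{The number of $\oplus$-sign types}, Quart. J. Math. Oxford 48 (1997).

\bibitem[St]{St} J.~Stembridge, \emph{The enumeration of totally symmetric plane partitions}, Adv. Math. 111 (1995).

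\bibitem[Wi]{Wi} J.~Wierzba, \emph{Contractions of symplectic varieties}, J. Algebraic Geom. 12 (2003).

\bibitem[WW]{WW} J.~Wierzba, J.~A.~Wi\'sniewski, \emph{Small contractions of symplectic 4-folds}, Duke Math. J. 120 (2003).

\end{thebibliography}

\end{document}
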